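\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lattice points in thin spherical shells]{On the variance and the distribution of lattice points in thin spherical shells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of points of $\Z^3$ in a thin shell about the origin, with random radius and a prescribed ratio of radii, is asymptotically Gaussian, and we determine its variance. The width may be anything from a constant down to just above the spacing of the spheres that carry lattice points. In particular it may be a negative power of the radius, a range in which the corresponding planar conjecture of Bleher and Lebowitz is open. We also obtain a Gaussian law for sums of three squares in intervals $(x,x+h]$ with $x\asymp X$, for every $h\to\infty$ up to $X^{1/3}$ and for almost every $h$ up to $X^{1/2}$. The results are unconditional.
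\end{abstract}

\maketitle

\section{Introduction}

Let $r(n)$ be the number of representations of $n$ as a sum of three squares, and write
\[
\sum_{0\le n\le x}r(n)=\frac{4\pi}{3}x^{3/2}+P(x).
\]
Then $P(y)-P(x)$ is the error made in replacing the number of lattice points in the shell $x<|v|^2\le y$ by its volume. We study the distribution of
\[
P(x+\delta x)-P(x)\qquad\text{and}\qquad P(x+h)-P(x)
\]
as $x$ ranges over $[X,2X]$. Put $H=\delta X$ or $H=h$ respectively. The shells have radius $R\asymp X^{1/2}$ and width $\asymp H/R$, so they are thin when $H\le X^{1/2}$.

In the plane, Bleher and Lebowitz \cite{BL} conjectured that the number of lattice points in an annulus has Gaussian fluctuations when the width tends to zero and the area tends to infinity. Hughes and Rudnick \cite{HR} proved this for widths that shrink more slowly than every power of the radius, and Wigman \cite{W} treated ellipses in the same range. The Gaussian laws for the divisor function \cite{LY} and for squarefree numbers \cite{GMR} in short intervals are likewise confined to subpolynomial ranges. These proofs compute all the moments, and at a polynomial scale only finitely many moments are accessible. For the primes the Gaussian law is a conjecture of Montgomery and Soundararajan \cite{MS}.

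In three dimensions, put
\[
\sigma^2=\frac{64\,\zeta(2)}{7\,\zeta(3)}.
\]
By work of Jarn\'ik \cite{J} and of Bleher and Dyson \cite{BD},
\[
\int_0^XP(x)^2\,dx\sim\frac{\sigma^2}{8}X^2\log X.
\]
Hulse, Kuan, Lowry-Duda and Walker \cite{HKLW} found a second main term with a power saving. Kang and Sobolev \cite{KS} studied the variance for thin shells about a Diophantine centre. We know of no earlier limit law for thin shells about the origin.

Our purpose is to solve this three-dimensional form of the Bleher--Lebowitz problem. The first theorem covers all widths.

\begin{mainthm}\label{A}
Suppose that $\delta X\to\infty$ and $\delta\le X^{-1/2}$. Then
\[
\int_X^{2X}\big|P(x+\delta x)-P(x)\big|^2\,\frac{dx}{x}\sim\sigma^2X\log(\delta X),
\]
and for any fixed $a<b$,
\[
\frac1X\meas\bigg\{x\in[X,2X]:\ a<\frac{P(x+\delta x)-P(x)}{\sigma\sqrt{x\log(\delta X)}}<b\bigg\}\longrightarrow\frac1{\sqrt{2\pi}}\int_a^be^{-u^2/2}\,du.
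\]
\end{mainthm}

\begin{mainthm}\label{B}
Suppose that $h\to\infty$ and $h\le X^{1/3}$. Then both conclusions of Theorem~\ref{A} hold with $P(x+h)$ in place of $P(x+\delta x)$ and $\log h$ in place of $\log(\delta X)$.
\end{mainthm}

\begin{mainthm}\label{C}
Suppose that $H\to\infty$ and $H\le X^{1/2}$. Then the conclusions of Theorem~\ref{B} hold uniformly for $h\in[H,2H]$ outside a set of measure $o(H)$.
\end{mainthm}

\begin{remark}
We have not been able to remove the exceptional set in Theorem~\ref{C} when $H>X^{1/3}$. Nor does the method apply to planar annuli. It relies on the variance being spread evenly over about $\log H$ dyadic ranges of frequency, which is special to dimension three.
\end{remark}

\begin{remark}
We approximate $x^{-1/2}P(x)$ by a sum of terms $e(\sqrt{mx})$ at frequencies below $X^{-1/3}$, and of terms $e(ax/q)$ at frequencies above $X^{-1/3}$. As in the variance calculations of Goldston and Montgomery \cite{GM}, Plancherel's formula lets us treat each range of frequency separately. We then add the ranges one at a time, in the manner of Lindeberg and of the theory of lacunary series \cite{SZ}. This needs only fourth moments, but it needs them without any loss. The bounds of Robert and Sargos \cite{RS} and of Huang \cite{Hu} lose an unbounded factor, so in Section~\ref{near} we separate the diagonal and obtain a power saving for the rest.
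\end{remark}

Throughout, $e(u)=e^{2\pi iu}$, and $c$ is a small positive constant that may change from line to line.

\section{Auxiliary lemmas}

\begin{lemma}\label{remez}
Let $B$ be a ball in $\R^k$, $k\le4$, and let $p\ne0$ be a real polynomial of degree at most $D$. Then for $\eta>0$,
\[
\meas\big\{v\in B:|p(v)|\le\eta\max_B|p|\big\}\ll\eta^{1/D}\meas B.
\]
\end{lemma}
\begin{proof}
This is the Remez inequality of Brudnyi and Ganzburg \cite{BG}.
\end{proof}

For any lattice $\Gamma\subset\R^4$ and any $R\ge1$ we have
\begin{equation}\label{doubling}
\#\{m\in\Gamma:|m|\le R\}\ll_R\#\{m\in\Gamma:|m|\le1\}.
\end{equation}
To see this, cover the larger ball by balls of radius $\frac12$ and take differences.

\begin{lemma}\label{density}
Let $R\ge1$ and $0<\beta\le\gamma\le1$. Let $\Gamma\subset\R^4$ be a lattice, and let $p$ be a real polynomial of degree at most $8$ with $|p|\le R$ on the unit ball. Let $\mathcal S$ be the set of $n\in\Gamma$ with $|n|\le R$ and $|p(n)|\le R\beta$ for which there are $v\in\Gamma$ and $t\in\R$ satisfying
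\[
0<|v|\le R\beta,\qquad|tv|\le R,\qquad|p(n+tv)|\ge\gamma/R.
\]
Then $\#\mathcal S\ll_R(\beta/\gamma)^{1/8}\,\#\{m\in\Gamma:|m|\le1\}$.
\end{lemma}
\begin{proof}
Let $V$ be the span of the lattice vectors of length at most $R\beta$. The lattice $\Gamma\cap V$ has a fundamental domain $\mathcal D\subset V$ that contains $0$ and has diameter $O(\beta)$.

Consider a coset $n+V$ with $n\in\mathcal S$. The sets $n'+\mathcal D$ with $n'\in\mathcal S\cap(n+V)$ are disjoint, and $p\ll\beta$ on them. They lie in a ball in $n+V$ of bounded radius on which $|p|$ reaches $\gamma/R$. By Lemma~\ref{remez} their number is $O((\beta/\gamma)^{1/8}/\meas\mathcal D)$. On the other hand, the coset contains $\gg1/\meas\mathcal D$ lattice points of bounded length. Now sum over the cosets and apply \eqref{doubling}.
\end{proof}

\begin{lemma}\label{RS}
Let $\alpha\ne0,1$, and let $b_1,\dots,b_4$ be real with $|b_i|\asymp1$. For every $\varepsilon>0$, the number of quadruples of positive integers $n_i\asymp N$ with $\sum b_in_i^\alpha\ll N^{\alpha-2}$ is $O(N^{2+\varepsilon})$.
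\end{lemma}
\begin{proof}
Robert and Sargos \cite[Theorem 2]{RS} proved that the inequality
\[
|n_1^\alpha+n_2^\alpha-n_3^\alpha-n_4^\alpha|\le\eta N^\alpha
\]
has $O(N^{2+\varepsilon}+\eta N^{4+\varepsilon})$ solutions with $N<n_i\le2N$.

Put $S(u)=\sum_{n\asymp N}e(un^\alpha)$ and $T=N^{2-\alpha}$. By Fej\'er's kernel and H\"older's inequality, our count is $O(T^{-1}\int_{|u|\ll T}|S(u)|^4du)$. Split $S$ into $O(1)$ dyadic pieces and use Fej\'er's kernel again. This reduces the lemma to the quoted bound with $\eta\asymp N^{-2}$.
\end{proof}

In the next two lemmas, and in Section~\ref{approx}, we write
\[
z=\tau+\frac iX\qquad\text{and}\qquad\hat g(z)=\int_0^\infty g(x)e(xz)\,dx.
\]

\begin{lemma}\label{shift}
Let $g$ be a measurable function with $g(x)\ll(1+x)^{O(1)}$. Let $1\le H\le X$, and suppose that $y'(x)\asymp1$ and $0\le y(x)-x\ll H$ on $[X/2,3X]$. Then
\[
\int_{X/2}^{3X}\big|g(y(x))-g(x)\big|^2dx\ll\int_{-\infty}^\infty|\hat g(z)|^2\min\{1,H|z|\}^2\,d\tau.
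\]
\end{lemma}
\begin{proof}
By Fourier inversion, $g(x)=\int\hat g(z)e(-xz)\,d\tau$ locally in $L^2$. Let $g_1$ be the part with $|z|\le1/H$, and let $g_2=g-g_1$. Apply Plancherel's formula to $g_2$ and to $g_1'$, using
\[
|g_1(y(x))-g_1(x)|^2\ll H\int_x^{x+O(H)}|g_1'(u)|^2du.\qedhere
\]
\end{proof}

\begin{lemma}\label{horo}
Let $2/X\le B\le1$ and $Y=XB^2$. For any $d_m$ of polynomial growth,
\[
\frac1{X^2}\int_{B\le|\tau|\le2B}\bigg|\sum_{m\ge1}d_m\,e\Big(-\frac m{4z}\Big)\bigg|^2\frac{d\tau}{|z|^5}\ll\frac1{Y^2}\sum_{m\ge1}|d_m|^2e^{-cm/Y}.
\]
\end{lemma}
\begin{proof}
Write $-1/(4z)=u+iv$. Then $v\asymp1/Y$, $u\ll1/B$ and $du/d\tau\asymp B^{-2}$. With $F(w)=\sum d_me(mw)$ we have
\[
\sup_{v\asymp1/Y}|F(u+iv)|^2\ll Y\int_{v\asymp1/Y}\big(|F(u+iv)|^2+Y^{-2}|F'(u+iv)|^2\big)dv.
\]
Integrate this over $O(1/B)$ periods in $u$ by Parseval's identity.
\end{proof}

\section{Near relations among square roots and among reciprocals}\label{near}

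Given non-zero real numbers $b_1,\dots,b_4$, we call $n\in\Z^4$ \emph{diagonal} if the indices split into two pairs $\{i,j\}$, each having $n_i=n_j$ and $b_ib_j<0$.

\begin{proposition}\label{prop}
Let $\alpha\in\{\frac12,-1\}$, $C\ge1$ and $0<\varepsilon\le\frac14$. There is an $\eta>0$ with the following property. If $\big||b_i|-1\big|\le N^{-5/4}$ for each $i$, then
\[
|b_1n_1^\alpha+b_2n_2^\alpha+b_3n_3^\alpha+b_4n_4^\alpha|\le N^{\alpha-2-\varepsilon}
\]
has $O_{C,\varepsilon}(N^{2-\eta})$ non-diagonal solutions in integers $N/C\le n_i\le CN$.
\end{proposition}

We count isolated solutions with auxiliary quadrics. This is in the spirit of the determinant method \cite{BP,HB} and of Huxley's major arcs \cite{Hx}. Each remaining solution lies on a line that produces many solutions of the weaker inequality in Lemma~\ref{RS}. Rational quadrics and lines play a similar part in the work of Eskin, Margulis and Mozes \cite{EMM}.

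\subsection{The surface}

We may assume that $N$ is large. It is enough to bound the set $\mathcal P$ of primitive non-diagonal solutions, because a solution with greatest common divisor $d$ gives a primitive one with $N/d$ in place of $N$. Put
\[
\Delta=N^{-2},\qquad y=y(n)=\frac{(n_1,n_2,n_3)}{n_4},\qquad\phi(y)=b_1y_1^\alpha+b_2y_2^\alpha+b_3y_3^\alpha+b_4.
\]
The points $y(n)$ with $n\in\mathcal P$ are distinct. They lie in a fixed compact subset of the positive octant and satisfy $\phi(y)\ll\Delta N^{-\varepsilon}$. The surface $\phi=0$ is an analytic graph $y_3=s(u)$ over $u=(y_1,y_2)$, and our points have $y_3-s(u)\ll\Delta N^{-\varepsilon}$.

We need two properties of this surface. First, the Hessian of $\phi$ is uniformly non-degenerate on the plane $\nabla\phi^\perp$ at points near the surface. Indeed, put $B_i=b_iy_i^\alpha$. After scaling the coordinates we are restricting $\sum_{i\le3}B_iw_i^2$ to the plane $\sum_{i\le3}B_iw_i=0$, and $B_1+B_2+B_3$ is close to $-b_4\ne0$.

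Secondly, when every $b_i=\pm1$, no polynomial $G\ne0$ of degree at most $2$ vanishes on an open piece of the surface. For $\alpha=\frac12$, the polynomial $G(v_1^2,v_2^2,\cdot\,)$ would have the four roots $(v_1\pm v_2\pm1)^2$. For $\alpha=-1$, the polynomial $G$ would be divisible by the irreducible cubic $y_1y_2y_3\phi(y)$.

Put $g(u)=G(u,s(u))$, and let $\|G\|$ be the largest absolute value of a coefficient of $G$. By compactness there is a $D\ge1$ such that, at each relevant point $u_0$, some derivative of $g$ of order at most $D$ is $\gg\|G\|$ in size. By continuity this persists for our $b_i$. Let $p$ be the Taylor polynomial of $g$ of degree $D$ at $u_0$, and let $M(\rho)=\max_{|u-u_0|\le\rho}|p(u)|$. For $\rho$ at most a small constant $\rho_0$, it follows that
\begin{equation}\label{type}
M(\rho)\gg\rho^D\|G\|\qquad\text{and}\qquad\max_{|u-u_0|\le\rho}|g(u)-p(u)|\ll\rho M(\rho).
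\end{equation}

Set
\[
\eta_0=\min\{\varepsilon/40,\,2/D\}\qquad\text{and}\qquad L=N^{\eta_0/(4D)}.
\]
We call $n\in\mathcal P$ \emph{isolated} if no other $n'\in\mathcal P$ has $|y(n')-y(n)|\le1/(LN)$.

\subsection{Isolated solutions}

Let $u_0$ be the projection of a point of $\mathcal P$. Use the coordinates
\[
\xi=u-u_0,\qquad w=y_3-s(u_0)-\nabla s(u_0)\cdot\xi.
\]
The surface is then $w=q(\xi)+O(|\xi|^3)$, where $q$ is a quadratic form of size $\asymp1$. Every polynomial of degree at most $2$ can be written as
\[
G=t\,(w-q(\xi))+\sum_{\mathfrak m}t_{\mathfrak m}\mathfrak m,
\]
where $\mathfrak m$ runs over the nine monomials in $\xi_1,\xi_2,w$ of degree at most $2$ other than $w$. These changes of basis are unipotent. Hence the polynomials in $y$ with integer coefficients form a lattice of covolume $1$ in the coordinates $(t,t_{\mathfrak m})$.

Give $\xi_i$ weight $1$ and $w$ weight $2$. The weights $k(\mathfrak m)$ of the nine monomials add up to $18$. Put $\rho_1=N^{-1+\varepsilon/40}$. Since $N^{\varepsilon/2}\Delta^9\rho_1^{-18}=N^{\varepsilon/20}$, Minkowski's theorem gives an integer polynomial $G\ne0$ with
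\[
|t|\le N^{\varepsilon/2}\qquad\text{and}\qquad|t_{\mathfrak m}|\le c\Delta\rho_1^{-k(\mathfrak m)}.
\]
For small $c$ we then have $|g|\le\Delta/(2C^2)$ on $|\xi|\le\rho_1$. Let $\rho\le\rho_0$ be the largest radius on which this bound holds. Since $\|G\|\ge1$, \eqref{type} gives
\[
\rho_1\le\rho\ll N^{-2/D}\qquad\text{and}\qquad M(\rho)\asymp\Delta.
\]

Let $M^*=\max|t_{\mathfrak m}|\rho^{k(\mathfrak m)}$. For $|\xi|\le\rho$ we have
\[
g=\sum_{\mathfrak m}t_{\mathfrak m}\mathfrak m(\xi,q(\xi))+O(\rho M^*+|t|\rho^3).
\]
The nine forms $\mathfrak m(\xi,q(\xi))$ are linearly independent, so $M^*\ll\Delta+|t|\rho^3$. Therefore
\[
\partial G/\partial w\ll|t|+M^*\rho^{-2}\ll N^{\varepsilon/2}\qquad(|\xi|\le\rho,\ w\ll\rho^2).
\]
Every $n\in\mathcal P$ with $|u-u_0|\le\rho$ thus has $G(y)=g(u)+O(\Delta N^{-\varepsilon/2})$. The integer $n_4^2G(y)$ has absolute value less than $1$, so it vanishes, and $g(u)\ll\Delta N^{-\varepsilon/2}$.

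Consider the isolated points with $|u-u_0|\le\rho$. The discs of radius $c/(LN)$ about their projections are disjoint and lie in $|\xi|\le2\rho$. On these discs
\[
p\ll\Delta\big(N^{-\varepsilon/2}+\rho+(\rho N)^{-1}\big)\ll\Delta N^{-\eta_0}.
\]
By Lemma~\ref{remez} there are $O(\rho^2L^2N^{2-\eta_0/D})$ such points.

We have attached a radius $\rho$ to each $u_0$. By Vitali's lemma there is a disjoint subfamily of the discs $|u-u_0|\le\rho/3$ whose triples cover all the projections. For this subfamily $\sum\rho^2\ll1$. Hence there are $O(N^{2-\eta_0/(2D)})$ isolated solutions.

\subsection{The remaining solutions}

For each non-isolated $n\in\mathcal P$, choose a neighbour $n'$. Write
\[
y(n')=y+d\ee,\qquad|\ee|=1,\qquad0<d\le1/(LN).
\]
Let $\ell(n)$ be the largest number not exceeding $N^{-1/4}$ such that $|\phi(y+t\ee)|\le\Delta$ for $|t|\le\ell(n)$. Since $d\,\partial_\ee\phi(y)\ll\Delta N^{-\varepsilon}+d^2$, Taylor's theorem gives
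\begin{equation}\label{long}
\ell(n)\gg Ld.
\end{equation}
On $|t|\le\ell(n)$, the function $\phi(y+t\ee)$ is within $O(\Delta)$ of its Taylor polynomial of degree $8$. Hence
\begin{equation}\label{markov}
\partial_\ee^k\phi(y)\ll\Delta\,\ell(n)^{-k}\qquad(0\le k\le8).
\end{equation}

We claim that $\ell(n)<N^{-1/4}$. Suppose not, and put $w_i=\ee_i/y_i$ for $i\le3$, together with $w_4=0$ and $B_4=b_4$. Then \eqref{markov} gives
\[
\sum_{i\le4}B_iw_i^k\ll N^{-5/4}\qquad(0\le k\le3).
\]
The $w_i$ split into two non-empty groups at distance $\gg1$ from each other. The monic polynomials having these groups as roots have resultant $\gg1$ in size. So there is a polynomial of degree at most $3$, with bounded coefficients, that equals $1$ on one group and $0$ on the other. It follows that the $B_i$ in each group sum to $O(N^{-5/4})$. Each group must then be a pair $\{i,j\}$ with $b_ib_j<0$ and $n_i-n_j\ll N^{-1/4}$. This makes $n$ diagonal, which proves the claim. Consequently
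\begin{equation}\label{exit}
|\phi(y\pm\ell(n)\ee)|=\Delta\quad\text{for one choice of sign.}
\end{equation}

Fix $\ell=2^i/N$ with $i\ge0$, and let $\mathcal P_\ell$ be the set of non-isolated $n$ with $\ell\le\max\{\ell(n),1/N\}<2\ell$. For $n\in\mathcal P_\ell$, the bound \eqref{markov} holds with $\ell$ in place of $\ell(n)$ when $k\ge2$. It also does so for $k=1$ if $\ell>1/N$. Define norms on $\R^3$ and $\R^3\times\R$ by
\[
\|v\|_n=\frac{|v|}\ell+\frac{\ell\dist(v,\R\ee)}\Delta+\frac{|\nabla\phi(y)\cdot v|}\Delta,\qquad
\|(v,v_4)\|^*_n=\frac{|v_4|+\|v-v_4y\|_n}N.
\]

Suppose that $v,v',v''$ have length $O(\ell)$ and lie within $O(\Delta/\ell)$ of $\R\ee$. By Taylor's theorem $\partial_\ee^2\phi(y+v)\ll\Delta/\ell^2$, and so
\begin{equation}\label{hess}
\nabla^2\phi(y+v)(v',v'')\ll\Delta.
\end{equation}
Now let $\tilde y$ be any point with $\|\tilde y-y\|_n\ll1$. By \eqref{hess} we have $\phi(\tilde y)\ll\Delta$, and replacing $y$ by $\tilde y$ changes the two norms by bounded factors. If $\ell>1/N$ we also have
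\[
\partial_\ee\phi(\tilde y)\ll\Delta/\ell\qquad\text{and}\qquad\partial_\ee^2\phi(\tilde y)\ll\Delta/\ell^2.
\]
By non-degeneracy, $\R\ee$ therefore makes an angle $O(\Delta/\ell^2)$ with one of two lines that depend only on $\tilde y$. This is also true, trivially, if $\ell=1/N$. Replacing $\R\ee$ by that line again changes the norms by bounded factors. Thus $\|\cdot\|_n^*$ is equivalent to one of two norms that depend only on $\tilde y$ and $\ell$.

Let $\mathcal N(n)=\{m\in\Z^4:\|m-n\|_n^*\le c\}$. Each $m\in\mathcal N(n)$ has $m_i\asymp N$ and $\|y(m)-y\|_n\ll1$, so it is counted by Lemma~\ref{RS}. We shall show that for every $m$,
\begin{equation}\label{double}
\sum_{\substack{n\in\mathcal P_\ell\\ m\in\mathcal N(n)}}\frac1{\#\mathcal N(n)}\ll L^{-1/80}.
\end{equation}
Summing over $m$ gives $\#\mathcal P_\ell\ll N^{2+\varepsilon'}L^{-1/80}$ for every $\varepsilon'>0$. As there are $O(\log N)$ values of $\ell$, the proposition will follow.

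Taking $\tilde y=y(m)$, we split the $n$ in \eqref{double} into two classes, within each of which the norms are equivalent. Fix $n_0$ in one class, and choose linear coordinates in which $\|\cdot\|^*_{n_0}$ is equivalent to the Euclidean norm. Every $n$ in the class has length $\asymp1$. By \eqref{doubling}, $\#\mathcal N(n)$ is comparable to the number of lattice points in the unit ball.

Let $\phi_8$ be the Taylor polynomial of $\phi$ of degree $8$ at $y(n_0)$, and define a form of degree $8$ by
\[
p(v,v_4)=\Delta^{-1}(v_4/N)^8\phi_8(v/v_4).
\]
At points of bounded length with $v_4\asymp N$, replacing $\phi_8$ by $\phi$ changes $p$ by $O(N^{-1/4})$. So $p$ is bounded near $n_0$, and hence on the unit ball. Also $p(n)\ll N^{-\varepsilon}\le1/L$ for each $n$ in the class.

For such an $n$, the plane $\Pi$ spanned by $n$ and $n'$ contains $E=(n_4\ell(n)\ee,0)$. This vector has bounded length by \eqref{markov}. By \eqref{exit}, $|p(n\pm E)|\gg1$ for one choice of sign, so $p|_\Pi$ is a binary form of size $\asymp1$. If $v\in\Pi$ and the lines $\R v$ and $\R n$ meet at an angle $\vartheta$, it follows that
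\[
\max_{|tv|\le1}|p(n+tv)|\gg\vartheta^8.
\]
Moreover
\[
n'=\frac{n_4'}{n_4}\Big(n+\frac d{\ell(n)}E\Big),
\]
so by \eqref{long} the lattice $\Pi\cap\Z^4$ has covolume $O(1/L)$. Let $v_1,v_2$ be a reduced basis of it, with $|v_1|\le|v_2|$.

If $|v_2|\le L^{-1/10}$, then one of $v_1,v_2$ has $\vartheta\gg1$. In this case $n$ satisfies the conditions of Lemma~\ref{density} with $\beta=L^{-1/10}$ and $\gamma=1$.

If $|v_2|>L^{-1/10}$, then $|v_1|\ll L^{-9/10}$. Since $n$ is primitive and has length $\asymp1$, it does not lie on $\R v_1$. Its distance from that line is therefore $\gg|v_2|$, and $v_1$ has $\vartheta\gg L^{-1/10}$. In this case the conditions hold with $\beta=L^{-9/10}$ and $\gamma=L^{-8/10}$.

In both cases $\beta/\gamma=L^{-1/10}$. Two applications of Lemma~\ref{density} give \eqref{double}, and Proposition~\ref{prop} is proved.

\section{The frequencies of the error term}\label{approx}

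From now on $H\to\infty$ and $H\le X^{1/2}$. The function $y=y(x)$ is either $(1+\delta)x$ with $\delta\asymp H/X$, or $x+h$ with $h\asymp H$. We write
\[
\|g\|^2=\frac1X\int_{X/2}^{3X}|g(x)|^2dx.
\]
Our upper bounds for trigonometric sums hold equally with $4X$ in place of $3X$, so they also apply after composition with $y$.

\subsection{The approximating sum}

Fix $0<\varepsilon<1/10$, and put
\[
A=\lceil1/\varepsilon\rceil,\qquad M_0=XH^{-2+2\varepsilon},\qquad M_1=X^{1/3-\varepsilon}.
\]
We define two sets of frequencies $\lambda$, each with coefficients $c_\lambda$ and a phase function $\psi$. The set $\Lambda_1$, which may be empty, is given by
\[
\lambda=\pm\frac12\sqrt{\frac mX}\quad(M_0\le m\le M_1),\qquad c_\lambda=-\frac{r(m)}{2\pi m},\qquad\psi(x)=2\sqrt{Xx}.
\]
The set $\Lambda_2$ consists of the reduced fractions $\lambda=-a/q$ with
\[
1\le|a|\le A\qquad\text{and}\qquad H^\varepsilon\le q/|a|\le\min\{H^{1-\varepsilon},X^{1/3-\varepsilon}\}.
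\]
For these we take $\psi(x)=x$ and
\begin{equation}\label{gauss}
c_{-a/q}=\frac i{aq^2}\bigg(\sum_{b\bmod q}e\Big(\frac{ab^2}q\Big)\bigg)^3,\qquad\text{so that}\qquad|c_{-a/q}|^2=\frac{\gamma(q)}{a^2q}.
\end{equation}
Here $\gamma(q)=1$, $0$ or $8$ according as $q$ is odd, $q\equiv2\pmod4$, or $4\mid q$. Let $\Lambda=\Lambda_1\cup\Lambda_2$, and define the real function
\[
f(x)=\sum_{\lambda\in\Lambda}c_\lambda e(\lambda\psi(x)).
\]

In both sets $\psi'\asymp1$ and $\psi''\ll1/X$, and distinct frequencies differ by $\gg_\varepsilon X^{-2/3}$. So for large $X$ and any $d_\lambda$, the mean value theorem for trigonometric sums gives
\begin{equation}\label{ls}
\Big\|\sum_{\lambda\in\Lambda}d_\lambda e(\lambda\psi)\Big\|^2\ll\sum_{\lambda\in\Lambda}|d_\lambda|^2.
\end{equation}

\begin{lemma}\label{mass}
Uniformly for $0<u<u'$, and with absolute implied constants,
\[
\sum_{u\le|\lambda|\le u'}|c_\lambda|^2\ll\log\frac{u'}u+o(1),\qquad
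\sum_{\lambda\in\Lambda}|c_\lambda|^2=\Big(\frac{\sigma^2}2+O(\varepsilon)+o(1)\Big)\log H.
\]
\end{lemma}
\begin{proof}
We use the asymptotic formula \cite{CKO}
\begin{equation}\label{rankin}
\sum_{m\le M}r(m)^2\sim\frac{8\pi^4}{21\zeta(3)}M^2.
\end{equation}
By partial summation, the mass of $\Lambda_1$ per unit of $\log|\lambda|$ tends to $16\pi^2/(21\zeta(3))=\sigma^2/2$.

For $a\ge1$, the periodic function $\gamma(q)1_{(a,q)=1}$ has mean $\frac52\varphi(a)/a$ if $a$ is odd and $\varphi(a)/a$ if $a$ is even. So the corresponding density for $\Lambda_2$ is
\[
5\sum_{\substack{a\le A\\ a\text{ odd}}}\frac{\varphi(a)}{a^3}+2\sum_{\substack{a\le A\\ a\text{ even}}}\frac{\varphi(a)}{a^3}=\Big(\frac{30}7+\frac27\Big)\frac{\zeta(2)}{\zeta(3)}+O(\varepsilon)=\frac{\sigma^2}2+O(\varepsilon).
\]
The two ranges of $\log|\lambda|$ have total length $(1+O(\varepsilon))\log H$.
\end{proof}

\begin{lemma}\label{remainder}
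We have
\[
\bigg\|\frac{P(y)-P(x)}{\sqrt x}-\big(f(y)-f(x)\big)\bigg\|^2\ll\varepsilon\log H+O_\varepsilon(1).
\]
\end{lemma}
\begin{proof}
For $\xi\in\Z^3$ with $|\xi|^2=m\ge1$ we have $\int_{|v|^2\le x}e(\xi\cdot v)\,dv=k_m(x)$, where
\[
k_m(x)=-\frac{\sqrt x\cos(2\pi\sqrt{mx})}{\pi m}+\frac{\sin(2\pi\sqrt{mx})}{2\pi^2m^{3/2}},\qquad
\hat k_m(z)=\frac{e(-m/4z)}{(-2\pi iz)(-2iz)^{3/2}}.
\]
Put
\[
P_1=\sum_{M_0\le m\le M_1}r(m)k_m\qquad\text{and}\qquad P_2(x)=\sqrt x\sum_{\lambda\in\Lambda_2}c_\lambda e(\lambda x).
\]
Then $P_1+P_2=\sqrt xf+O(\log X)$, and $\|f\|^2\ll\log H$. By Lemma~\ref{shift} it is enough to bound
\begin{equation}\label{target}
\frac1{X^2}\int_{-\infty}^\infty\big|\hat P-\hat P_1-\hat P_2\big|^2\min\{1,H|z|\}^2d\tau.
\end{equation}
With $\theta(z)=\sum_{n\ge0}r(n)e(nz)$, Poisson summation gives
\[
\hat P(z)=\frac{\theta(z)-(-2iz)^{-3/2}}{-2\pi iz}=\sum_{m\ge1}r(m)\hat k_m(z).
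\]
Also
\[
\hat P_2(z)=\sum_{-a/q\in\Lambda_2}c_{-a/q}\big(-2i(z-a/q)\big)^{-3/2}.
\]

Take the Farey dissection of the $\tau$-line of order $\lfloor\sqrt X\rfloor$. Outside its own arc, a term of $\hat P_2$ has $L^2$ norm $O(\sqrt{qX})$. The sum of these norms is $O_\varepsilon(X)$. We may therefore restrict each term to its own arc, which lies in $|\tau|>X^{-1/3}$.

\emph{The range $|\tau|\le X^{-1/3}$.} The part $|\tau|\ll1/X$ is exponentially small. By Lemma~\ref{horo}, a dyadic range with $Y=XB^2\le X^{1/3}$ contributes
\[
\ll\min\Big\{1,\frac{H^2Y}X\Big\}\cdot\frac1{Y^2}\sum_{\substack{m\ge1\\ m\notin[M_0,M_1]}}r(m)^2e^{-cm/Y}.
\]
By \eqref{rankin} the second factor is always $O(1)$. It is $O((M_0/Y)^2+e^{-cM_1/Y})$ when $M_0\le Y\le M_1$. Only $O(1+\varepsilon\log H)$ dyadic values of $Y$ lie in $[X/H^2,X^{1/3}]$ and outside $[M_0,M_1]$. So this range contributes $O(1+\varepsilon\log H)$.

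\emph{The range $|\tau|>X^{-1/3}$.} Here $\hat P_1$ contributes $O(1)$, by Lemma~\ref{horo} for $|\tau|\le1$ and trivially beyond. On the arc about $a/q$, put $w=z-a/q$, so that $q^2X|w|^2\ll1$. Poisson summation gives
\[
\theta(z)=\bigg(\frac{(-2iw)^{-1/2}}q\sum_{k\in\Z}e\Big(-\frac{k^2}{4q^2w}\Big)\sum_{b\bmod q}e\Big(\frac{ab^2+kb}q\Big)\bigg)^3.
\]
The Gauss sums are $O(\sqrt q)$. On expanding the cube, the terms with some $k\ne0$ therefore total
\[
\ll(q|w|)^{-3/2}\exp\big(-c/(q^2X|w|^2)\big)\ll X^{3/4}.
\]
Hence
\[
\hat P(z)=c_{-a/q}(-2iw)^{-3/2}+O(X^{3/4}/|\tau|),
\]
with $c_{-a/q}$ defined by \eqref{gauss} for every $a\ne0$. The error contributes $O(X^{-1/6})$ to \eqref{target}. The main term cancels against $\hat P_2$ if $-a/q\in\Lambda_2$. The other arcs contribute
\[
\ll\sum_{a\ne0}\frac1{a^2}\sum_{\substack{q\le2|a|X^{1/3},\ (a,q)=1\\ -a/q\notin\Lambda_2}}\frac1q\min\Big\{1,\frac{H|a|}q\Big\}^2.
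\]
The inner sum is $O(\log(2|a|H))$ for all $a$, and $O(\log(2|a|)+\varepsilon\log H)$ for $|a|\le A$. The total is $O(1+\varepsilon\log H)$.
\end{proof}

\subsection{Pairs of frequencies}

Fix $K\ge2$, and let the $j$-th \emph{block} be the set of $\lambda\in\Lambda$ with $K^j\le|\lambda|<K^{j+1}$. For large $X$ no block meets both $\Lambda_1$ and $\Lambda_2$. Every non-empty block has
\begin{equation}\label{range}
H^{-1+\varepsilon}\ll_KK^j\le H^{-\varepsilon}.
\end{equation}
With $\lambda$ and $\mu$ running over one block, define
\begin{align*}
Z(x_1,x_2)&=\sum_\lambda|c_\lambda|^2e\big(\lambda\psi(x_1)-\lambda\psi(x_2)\big),\\
B_\xi(x_1,x_2)&=\sum_{\lambda+\mu\ne0}\xi(\lambda,\mu)c_\lambda c_\mu\,e\big(\lambda\psi(x_1)+\mu\psi(x_2)\big).
\end{align*}
By Lemma~\ref{mass}, for fixed $0<\omega<\frac12$ we have
\begin{equation}\label{close}
\sum_{|\lambda+\mu|\le\omega K^j}|c_\lambda c_\mu|^2\ll_K\omega+o(1).
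\end{equation}

\begin{lemma}\label{pair}
Uniformly in $j$, in $0\le\delta\ll H/X$ and in bounded $\xi$,
\[
\big\|B_\xi(x+\delta x,x)\big\|^2\ll\sum_{\lambda+\mu\ne0}|\xi(\lambda,\mu)c_\lambda c_\mu|^2+o(1).
\]
If $\delta\asymp H/X$, then also $\|Z(x+\delta x,x)\|=o(1)$.
\end{lemma}
\begin{proof}
We have $\psi(x+\delta x)=\beta\psi(x)$, with $\beta=\sqrt{1+\delta}$ or $\beta=1+\delta$. Substitute $u=\psi(x)$, insert a smooth majorant and expand the square. Up to a negligible error, only the quadruples with
\begin{equation}\label{quad}
|\beta\lambda+\mu-\beta\lambda'-\mu'|\le X^{-1+\varepsilon}
\end{equation}
contribute.

In $\Lambda_1$ the frequencies are $\pm n^{1/2}/(2\sqrt X)$ with $n=m$. In $\Lambda_2$ they are $\pm A!\,n^{-1}$ with $n=A!\,q/|a|$. Within one block the integers $n$ all have the same order $N$, where
\[
H^\varepsilon\ll N\ll_\varepsilon X^{1/3-\varepsilon}.
\]
For large $X$ we have
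\[
2X^{-1/2+\varepsilon}\le N^{-3/2-\varepsilon},\qquad X^{-1+\varepsilon}\le N^{-3-\varepsilon},\qquad\beta-1\le N^{-5/4}.
\]
So Proposition~\ref{prop} applies to \eqref{quad} for each choice of signs. Since $r(m)\ll m^{1/2+o(1)}$, we have $c_\lambda\ll N^{-1/2+o(1)}$ in both sets. The non-diagonal quadruples therefore contribute $O(N^{-\eta/2})=o(1)$. As $\lambda+\mu\ne0$, a diagonal quadruple has $\{\lambda',\mu'\}=\{\lambda,\mu\}$. This proves the first assertion.

For the second, direct integration gives
\[
\|Z(x+\delta x,x)\|^2\ll\sum_{\lambda,\mu}\frac{|c_\lambda c_\mu|^2}{1+H|\lambda-\mu|}\ll_K\omega+o(1)+\frac1{\omega H^\varepsilon},
\]
by \eqref{range} and \eqref{close}. Here $\omega$ is arbitrary.
\end{proof}

\section{Proofs of main theorems}

\subsection{Proof of Theorem \ref{A}}

Take $H=\delta X$ and $y=x+\delta x$. Fix a smooth function $w\ge0$, supported in $(\frac12,3)$ and with integral $1$, and write
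\[
\E g=\frac1X\int g(x)w(x/X)\,dx.
\]
Fix a real number $s$, and put $t=s/\sqrt{\log H}$. Implied constants may depend on $w$ and $s$, but they depend on $K$ only where indicated.

Let $f_j$ be the part of $f$ that comes from the $j$-th block, and let $v_j$ be the sum of $|c_\lambda|^2$ over that block. Put
\[
F_j(x)=f_j(y)-f_j(x)\qquad\text{and}\qquad S_j=\sum_{i\le j}F_i.
\]
We estimate the change in $\E e^{itS_j}$ when one block is added.

\emph{The linear term.} We have $f_j=G_j'/\psi'$, where
\[
G_j=\sum_\lambda\frac{c_\lambda}{2\pi i\lambda}e(\lambda\psi),
\]
and likewise $f_j\circ y=(G_j\circ y)'/(\psi\circ y)'$. By \eqref{ls} and Lemma~\ref{mass}, applied on dyadic ranges,
\[
\|G_j\|\ll K^{-j}\qquad\text{and}\qquad\|S_{j-1}'\|\ll K^j.
\]
It is essential that these constants do not depend on $K$. For any smooth $g$, integration by parts gives
\begin{equation}\label{linear}
\E(gF_j)\ll K^{-j}\big(\|g'\|+X^{-1}\|g\|\big).
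\end{equation}
In particular $\E(e^{itS_{j-1}}F_j)\ll|t|$ when $s\ne0$ and $X$ is large.

\emph{The quadratic term.} Let $g=e^{itS_{j-1}}$, so that $\|g'\|\ll|t|K^j$. We claim that, uniformly in $j$,
\begin{equation}\label{quadratic}
\E(gF_j^2)=2v_j\,\E g+o(1).
\end{equation}
Fix $\omega$, and let $\xi_1$ be the indicator function of $|\lambda+\mu|\le\omega K^j$. Let $\xi_2,\xi_3,\xi_4$ vanish on this set, and elsewhere put
\[
\xi_2=\frac{K^j}{\lambda+\mu},\qquad\xi_3=\frac\lambda{\lambda+\mu},\qquad\xi_4=\frac\mu{\lambda+\mu}.
\]
Let $(x_1,x_2)$ be one of $(x,x)$, $(y,y)$ and $(y,x)$. Evaluating every function at this pair, we have
\[
f_j(x_1)f_j(x_2)=Z+B_{\xi_1}+B_{\xi_3}+B_{\xi_4}.
\]
Lemma~\ref{pair} (with $\delta=0$ for the first two pairs) and \eqref{close} give
\[
\|B_{\xi_1}\|^2\ll_K\omega+o(1)\qquad\text{and}\qquad\|B_{\xi_i}\|\ll_{K,\omega}1\quad(i=2,3,4).
\]
Since $(\psi\circ y)'=\psi'+O(H/X)$, we also have
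\[
\frac{K^{-j}}{2\pi i}\frac d{dx}B_{\xi_2}=\psi'\cdot(B_{\xi_3}+B_{\xi_4})+O\Big(\frac HX\big(|B_{\xi_3}|+|B_{\xi_4}|\big)\Big).
\]
Integrating by parts and using \eqref{range}, we obtain
\[
\E\big(g(B_{\xi_3}+B_{\xi_4})\big)\ll_{K,\omega}|t|+H/X=o(1).
\]
Finally, $Z=v_j$ for the first two pairs, while $\|Z(y,x)\|=o(1)$ by Lemma~\ref{pair}. As $\omega$ is arbitrary, \eqref{quadratic} follows.

\emph{The cubic term.} We have $f_j^2=v_j+B_1(x,x)$. Lemma~\ref{pair} therefore gives $\E F_j^4\ll_K1$, and so $\E|F_j|^3\ll_K1$.

Expanding $e^{itF_j}$ to second order, we conclude that for large $X$,
\[
\E e^{itS_j}=(1-t^2v_j)\,\E e^{itS_{j-1}}+O(t^2).
\]
There are $O(\log H/\log K)$ non-empty blocks. Iterating over them and using Lemma~\ref{mass}, we get
\[
\E e^{it(f(y)-f(x))}=e^{-\sigma^2s^2/2}+O\Big(\varepsilon+\frac1{\log K}\Big)+o(1).
\]
By Lemma~\ref{remainder} we may replace $f(y)-f(x)$ by $(P(y)-P(x))/\sqrt x$ at a cost of $O(\sqrt\varepsilon)+o(1)$. Letting $K\to\infty$ and $\varepsilon\to0$ gives
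\begin{equation}\label{char}
\E\exp\bigg(is\,\frac{P(y)-P(x)}{\sqrt{x\log H}}\bigg)\longrightarrow e^{-\sigma^2s^2/2}.
\end{equation}

For the variance, apply \eqref{linear} with $g=S_{j-1}$ and \eqref{quadratic} with $s=0$. They show that
\[
\E S_j^2=\E S_{j-1}^2+2v_j+O(1).
\]
Summing over the blocks and using the same two lemmas, we find that
\begin{equation}\label{var}
\E\,\frac{|P(y)-P(x)|^2}{x\log H}\longrightarrow\sigma^2.
\end{equation}
By L\'evy's continuity theorem, \eqref{char} and \eqref{var} prove the theorem with the weight $w$. We remove the weight by approximating the indicator function of $[1,2]$ from above and below. \qed

\subsection{Proof of Theorem \ref{B}}

Take $H=h$ and $y=x+h$. The previous proof used the special form of $y$ only to estimate $\|B_\xi(y,x)\|$ and $\|Z(y,x)\|$.

Since $h\le X^{1/3}$, we have $M_0>M_1$. So $\Lambda_1$ is empty and $\psi(x)=x$. Then $B_\xi(x+h,x)=B_{\xi'}(x,x)$, where $\xi'(\lambda,\mu)=e(\lambda h)\xi(\lambda,\mu)$, and Lemma~\ref{pair} applies with $\delta=0$.

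It remains to consider
\[
Z(x+h,x)=\sum_{a,q}\frac{\gamma(q)}{a^2q}\,e\Big(-\frac{ah}q\Big),
\]
where the sum is over one block. Here $q\asymp Q$ with $h^\varepsilon\ll Q\ll h^{1-\varepsilon}$. Fix $a$, and split $q$ into progressions modulo $4|a|$. The $k$-th derivative of the phase has size $(h/Q)Q^{-k}$, and $Q^\varepsilon\ll h/Q\ll Q^{1/\varepsilon}$. Van der Corput's derivative tests \cite[Chapter 2]{GK} bound the partial sums of the exponentials by $O(Q^{1-c})$, with $c=c(\varepsilon)>0$. Partial summation gives $Z(x+h,x)=o(1)$, and the proof concludes as before. \qed

\subsection{Proof of Theorem \ref{C}}

We use the substitution $h=\delta x$ of Saffari and Vaughan \cite{SV}; see also \cite{GM} and \cite[Section 5.3]{BKS}. For any continuous function $B$ of two variables it gives
\[
\frac1H\int_H^{2H}\|B(x+h,x)\|^2dh\ll\frac XH\int_{H/3X}^{4H/X}\|B(x+\delta x,x)\|^2d\delta.
\]
The functions $Z$ and $B_{\xi_1},\dots,B_{\xi_4}$ depend on $H$ but not on $h$. By Lemma~\ref{pair}, the bounds we used for their norms therefore hold for $y=x+h$ in mean square over $h\in[H,2H]$. Every other estimate in the proof of Theorem~\ref{A} holds uniformly in $h$.

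It follows that the error in \eqref{quadratic} is $o(1)$ in mean absolute value over $h$, uniformly in $j$. Hence \eqref{char} and \eqref{var} hold in the same sense. We may integrate \eqref{char} against the Fourier transform of any smooth compactly supported test function, by dominated convergence. Approximating indicator functions as before, and noting that $\log h\sim\log H$, we see that both conclusions hold in measure with respect to $h$. A diagonal argument over rational $a$ and $b$ then gives a single exceptional set of measure $o(H)$. \qed

\end{document}
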